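\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem*{thmbis}{Theorem 1bis}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\LY}{\mathcal L}
\newcommand{\one}{\mathbf 1}

\title{\large\textbf{ON THE LOCALITY OF THE GAP OF HEISENBERG MAGNETS}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Lee--Yang theorem is used to study the gap of magnets when no symmetry-breaking field is present. For a class of quantum spin systems containing all bipartite Heisenberg antiferromagnets with bounded short-range couplings, of any spin and in any dimension, it is shown that the spectral gap is a \emph{local} quantity: it is given, up to an error $O(R^{-1}\log R)$, by an explicit formula involving only balls of radius $R$. In particular, the gap on a torus of side $L$ lies within $O(L^{-1}\log L)$ of its thermodynamic limit. This is a finite-size criterion of Knabe's type for Hamiltonians that are not frustration-free, and it is optimal up to the logarithm. It also follows that the gap is computable and H\"older continuous in the couplings, uniformly in the volume. For classical $N$-vector models, the method gives the Simon--Lieb inequality for every $N$, up to a polynomial factor.
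\end{abstract}

\section{Aim of the Analysis and Models to be Studied}

This paper is concerned with the gap of spin systems that obey the Lee--Yang theorem. In a non-zero field $h$, the gap is well understood. Extending work of Penrose and Lebowitz \cite{PL74}, Fr\"ohlich and Rodriguez \cite{FR17} showed that the mass gap of classical ferromagnets is at least of order $|h|$ for small $h$, and indicated that quantum XY and Heisenberg models can be treated similarly. Spectral gaps of quantum Lee--Yang Hamiltonians in a field are studied in \cite{RT26}; see also \cite{WBGL26,We26}. A bound proportional to the field says nothing at $h=0$. There the gap may or may not vanish, and deciding between the two is the content of questions such as Haldane's conjecture \cite{Ha83}. We show that the Lee--Yang theorem controls the gap at $h=0$ as well: \emph{the gap is determined, with an explicit error, by subsystems of bounded size}.

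No such statement holds for general Hamiltonians, since the existence of a gap is undecidable \cite{CPW15}. Finite-size criteria are known in two main settings. For frustration-free Hamiltonians, they go back to Knabe \cite{Kn88}; see \cite{GM16,LM19,An20}. For ferromagnets satisfying Griffiths' second inequality, they follow from the inequality of Simon \cite{Si80} as improved by Lieb \cite{Li80} and Rivasseau \cite{Ri80}. Heisenberg antiferromagnets are not frustration-free, and monotonicity of their correlations in the couplings is not available. A uniform gap has recently been proved for the spin-one chain with boundary fields \cite{OAI26}, but I am not aware of an earlier criterion covering all spins, all dimensions and inhomogeneous couplings. For classical spins with three or four components, Simon's inequality is due to Aizenman and Simon \cite{AS80}. Their version involves the correlations of the whole system, so it is not a finite-size criterion.

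Our substitute for monotonicity is the following observation. The correlation between the centre of a box and its boundary is the derivative at $0$ of a function with positive real part, namely the magnetization induced by a boundary field. This derivative is comparable, up to a polynomial factor, to the value of the function at a strong field. But a strong field hides the exterior of the box. Hence the correlation is the same, up to a polynomial factor, in \emph{all} Lee--Yang systems containing the box. The use of the Lee--Yang theorem as a source of correlation inequalities goes back to Newman \cite{Ne75}.

We now describe the quantum models; classical ones are treated in Section \ref{S:epi}. Fix $d,D\ge1$. Let $(V,E)$ be a finite graph, and let $B_r(x)$ be the ball of radius $r$ around $x$ in the graph distance. We assume that
\begin{equation}\tag{C1}\label{C1}
\text{all degrees are at most $D$, and $|B_r(x)|\le Dr^d$ for all $x\in V$, $r\ge1$.}
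\end{equation}
Each site carries a spin $\frac12$, with Pauli matrices $\sigma^1_x,\sigma^2_x,\sigma^3_x$. The Hamiltonian is
\begin{equation}\label{H}
H=-\sum_{\{x,y\}\in E}\ \sum_{i=1}^3J^i_{xy}\sigma^i_x\sigma^i_y-\sum_{x\in V}b_x\sigma^2_x,
\end{equation}
where
\begin{equation}\tag{C2}\label{C2}
1\ge J^1_{xy}\ge J^2_{xy}\ge|J^3_{xy}|,\qquad 0\le b_x\le1 .
\end{equation}
No translation invariance and no lower bound on the couplings are required. The \emph{gap} is $\Delta(H)=E_1-E_0$, where $E_0\le E_1\le\dots$ are the eigenvalues of $H$, repeated according to multiplicity. Thus $\Delta(H)>0$ includes uniqueness of the ground state.

If the norms of the terms involving some site sum to at most $M$, then $\Delta\le2M$. Indeed, a unitary at that site which cyclically permutes an eigenbasis of the reduced density matrix maps a ground state to an orthogonal state, of energy at most $E_0+2M$. In particular,
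\begin{equation}\label{gapbound}
\Delta(H)\le 6D+2 .
\end{equation}

\noindent\textit{Remarks.} (i) On a bipartite graph, a rotation by $\pi$ around the $3$-axis on one sublattice turns $\sum J_{xy}\,\vec\sigma_x\cdot\vec\sigma_y$, with $0\le J_{xy}\le1$, into \eqref{H} with $J^1=J^2=-J^3=J$ and $b=0$. Similarly, after permuting the axes and rescaling, \emph{every} XYZ model with constant couplings on a bipartite graph satisfies \eqref{C2}.

(ii) Higher spins are included. Write a spin $S$ as the sum of $2S$ spins $\frac12$, and couple each pair of these by $-\lambda\,\vec\sigma\cdot\vec\sigma'$. The total spin at each original site is conserved, and lowering it costs at least $2\lambda$. Let $M$ bound the sum of the norms of the original terms at any site. Consider a sector in which the spin is not maximal precisely on a set $A\ne\emptyset$. Deleting the original terms that touch $A$, in this sector and in the maximal one, shows that its energies are at least $E_0+2(\lambda-M)|A|$. For $\lambda=2M$, the new model therefore has the same gap as the original one. After rescaling, it satisfies \eqref{C1} and \eqref{C2}, with $D$ depending on $S$.

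\medskip
We use the basis $|s\rangle$, $s\in\{\pm1\}^V$, in which $\sigma^1_x$ is multiplication by $s_x$ and $\sigma^2_x$ flips $s_x$. In this basis, $H$ is real and symmetric. Introduce the four \emph{gates}
\begin{align*}
\mathsf M_{xy}&=\tfrac12(1+\sigma^1_x\sigma^1_y),&
\mathsf X_{xy}&=\tfrac12(1+\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y+\sigma^3_x\sigma^3_y),\\
\mathsf C_x&=1+\sigma^2_x,&
\mathsf U_{xy}&=\tfrac12(1+\sigma^1_x\sigma^1_y+\sigma^2_x\sigma^2_y-\sigma^3_x\sigma^3_y).
\end{align*}
On the sites concerned, their matrix elements between $s$ and $s'$ are the indicators of the following constraints:
\begin{equation}\label{gates}
\begin{aligned}
\mathsf M&:\ s_x=s_y=s'_x=s'_y,&\qquad \mathsf X&:\ s_x=s'_y,\ s_y=s'_x,\\
\mathsf C&:\ \text{no constraint},& \mathsf U&:\ s_x=s_y,\ s'_x=s'_y .
\end{aligned}
\end{equation}
Up to an additive constant,
\begin{equation}\label{rates}
-H=\sum_{e\in E}\big[2(J^1_e-J^2_e)\mathsf M_e+(J^2_e+J^3_e)\mathsf X_e+(J^2_e-J^3_e)\mathsf U_e\big]+\sum_xb_x\mathsf C_x .
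\end{equation}
All coefficients are non-negative, and those of an edge $e$ sum to $2J^1_e$.

Finally, we state the Lee--Yang theorem in the form we need. A function $F\ge0$ of finitely many variables $s_w=\pm1$ belongs to the class $\LY$ if $F(-s)=F(s)$, $F(+,\dots,+)>0$, and
\begin{equation}\label{LYdef}
\sum_sF(s)\prod_w(1+z_ws_w)\neq0\quad\text{whenever all }\Re z_w>0 .
\end{equation}
With $\zeta_w=(1-z_w)/(1+z_w)$, this says that $\sum_sF(s)\prod_{w:s_w=-1}\zeta_w$ has no zero in the open unit polydisc. By Asano's contraction lemma \cite{As70,Ru10}, $\LY$ is closed under pointwise products, whether or not the factors share variables. By Hurwitz's theorem, it is closed under summation over a variable, and under limits for which $F(+,\dots,+)>0$. It contains the indicator of $s_w=s_{w'}$. The theorem of Asano and Suzuki--Fisher \cite{As70,SF71} gives
\begin{equation}\label{SF}
(s,s')\mapsto\langle s|e^{-tH}|s'\rangle\quad\text{belongs to $\LY$, for all }t\ge0 .
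\end{equation}
Here is the short verification. By the Trotter formula, it suffices to consider $1+\varepsilon\mathsf G$, for $\varepsilon>0$ and a gate $\mathsf G$. For $\mathsf M$ and $\mathsf C$, the kernel is a ferromagnetic Ising bond, multiplied for $\mathsf M$ by equality constraints. For $\mathsf X$ and $\mathsf U$, its polynomial is, after relabelling,
\[
(1+\zeta_1\zeta_3)(1+\zeta_2\zeta_4)+\varepsilon(1+\zeta_1\zeta_4)(1+\zeta_2\zeta_3).
\]
A zero would give $\psi(\zeta_1)+\varepsilon\psi(\zeta_2)=0$, where $\psi(\zeta)=(1+\zeta\zeta_3)/(1+\zeta\zeta_4)$. This is impossible, because $\psi$ maps the unit disc onto a convex set not containing $0$.

\medskip
\noindent Unless stated otherwise, positive constants $c,c_0,c_1,\dots$ depend only on $d$ and $D$, and can be computed from the proofs. Only the numbered ones keep their values.

\section{Locality of the Gap}

We use the Lieb--Robinson bound \cite{LR72,NS06} in the following form. There is a constant $v=v(D)$ such that, for $x\ne y$ and real $t$,
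\begin{equation}\label{LR}
\big\|[e^{itH}\sigma^1_xe^{-itH},\sigma^1_y]\big\|\le2(e^{v|t|}-1)\,e^{-\operatorname{dist}(x,y)} .
\end{equation}
Given an integer $R\ge2$, set
\begin{equation}\label{T}
T=\kappa R,\qquad\kappa=\min\Big\{\frac1{8v},\frac1{12D+4}\Big\}.
\end{equation}
For $x\in V$, write $B=B_R(x)$. Let $H_B$ be the sum of the terms of \eqref{H} supported in $B$, and let $\Xi=\sum_{s\in\{\pm1\}^B}|s\rangle$. For $y\in B$ and $0\le\tau\le T$, define
\[
g_x(y,\tau)=\frac{\langle\Xi,\,e^{-(T-\tau)H_B}\,\sigma^1_y\,e^{-\tau H_B}\,\sigma^1_x\,e^{-TH_B}\,\Xi\rangle}{\langle\Xi,\,e^{-2TH_B}\,\Xi\rangle}.
\]
This is the two-point function of the space-time box $B\times[-T,T]$ with free boundary conditions. It lies in $[0,1]$; see Section \ref{S:cl}. We sum it over the boundary of the box:
\begin{equation}\label{phi}
\phi_R(x)=\sum_{y\in B}g_x(y,T)+\sum_{u\in B,\,w\notin B}J^1_{uw}\int_0^Tg_x(u,\tau)\,d\tau,\qquad\phi_R=\max_{x\in V}\phi_R(x).
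\end{equation}
The number $\phi_R(x)$ depends only on the terms of $H$ that touch $B_R(x)$.

\begin{thm}[A local formula for the gap]\label{T:main}
Assume \eqref{C1} and \eqref{C2}. For every $R\ge2$,
\begin{equation}\label{main}
c_0^{-1}R^{-3d-3}\,e^{-T\Delta(H)}\le\phi_R\le c_0R^{4d+4}\,e^{-T\Delta(H)} .
\end{equation}
Consequently,
\begin{equation}\label{main2}
\Big|\Delta(H)-\frac1T\log\frac1{\phi_R}\Big|\le c\,\frac{\log R}R .
\end{equation}
\end{thm}

\noindent\textit{Remark.} One cannot replace $T^{-1}\log(1/\phi_R)$ by the smallest gap of the operators $H_B$. Cutting out a ball may create free spins at its boundary, as already happens for a chain of decoupled dimers.

\begin{proof}
Write $\Delta=\Delta(H)$. If $\Delta>0$, let $\Omega$ be the real normalized ground state, and set
\[
f_{xy}(z)=\langle\Omega,\sigma^1_y\,e^{-z(H-E_0)}\,\sigma^1_x\Omega\rangle .
\]
The operator $\prod_y\sigma^2_y$ commutes with $H$ and anticommutes with $\sigma^1_x$. Hence $\sigma^1_x\Omega\perp\Omega$, and
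\begin{equation}\label{fdecay}
|f_{xy}(z)|\le e^{-\Delta\Re z}\quad\text{for }\Re z\ge0 .
\end{equation}
For any value of $\Delta$, let $F_t(s,s')$ be the probability distribution proportional to $\langle s|e^{-tH}|s'\rangle$. We need three lemmas. The first compares the whole system with its balls. It is the main step, and is proved in Section \ref{S:cl}.

\begin{lem}[Passing between a ball and the whole system]\label{L:pass}\leavevmode

\noindent i) For $k\ge1$, $t=(k+2)T$ and $y,y'\in V$,
\[
\langle s_ys'_{y'}\rangle_{F_t}\le|V|\,\big(c_1R^{3d+3}\phi_R\big)^k .
\]
ii) If $\Delta>0$, then, for every $x\in V$,
\[
\phi_R(x)\le cR^{4d+4}\Big(\max_y|f_{xy}(T)|+\max_{u:\operatorname{dist}(x,u)=R}\ \sup_{0<\tau\le T}|f_{xu}(\tau)|\Big),
\]
where a maximum over the empty set is $0$.
\end{lem}

The second lemma says that, within $\LY$, two-point functions control all correlations between two groups of variables. It will exclude low-lying states that are invisible to $\sigma^1$.

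\begin{lem}[Factorization]\label{L:fact}
Let $F\in\LY$ be a probability distribution on $\{\pm1\}^V\times\{\pm1\}^V$, with marginals $F^{(1)},F^{(2)}$, and let $\eta=\sum_{y,y'}\langle s_ys'_{y'}\rangle_F$. Then
\[
|F(s,s')-F^{(1)}(s)F^{(2)}(s')|\le C_V\,\eta\quad\text{for all }s,s',
\]
where $C_V$ depends only on $|V|$.
\end{lem}

\begin{proof}
Let $Z(p,q)=\langle\prod_y(1+ip_ys_y)(1+iq_ys'_y)\rangle_F$. This is an even polynomial with real coefficients, affine in each variable. By \eqref{LYdef} and evenness, it does not vanish when all variables lie in the upper half-plane. Choose $r=r(|V|)>0$ such that $|Z-1|\le\frac12$ whenever all variables have modulus at most $2r$, and set $L=-\log Z$.

When all variables lie in the upper half-plane, $\partial L/\partial q_y$ is either $0$ or of the form $-1/(q_y-q_*)$ with $\Im q_*\le0$. So its imaginary part is non-negative, and the same holds for $\partial L/\partial p_y$. By continuity, this remains true when some variables are real, as long as $Z\neq0$. It follows that
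\begin{equation}\label{mixed}
\frac{\partial^2L}{\partial p_y\,\partial q_{y'}}\ge0\quad\text{on }[-r,r]^V\times[-r,r]^V .
\end{equation}
Let $\ell(\alpha,\beta)=L(\alpha\one,\beta\one)$, where $\one=(1,\dots,1)$. For fixed $\beta\in[-r,r]$, the function $\alpha\mapsto\partial_\beta\ell$ is real rational, has non-negative imaginary part in the upper half-plane, and has no pole in $[-2r,2r]$. Its derivative is therefore of the form $a_0+\sum_ja_j(\alpha_j-\alpha)^{-2}$, with $a_j\ge0$ and real $\alpha_j$, $|\alpha_j|>2r$. On $[-r,r]$, this is at most four times its value at $0$. Exchanging the roles of $\alpha$ and $\beta$, we obtain
\[
\partial_\alpha\partial_\beta\ell\le16\,\partial_\alpha\partial_\beta\ell(0,0)=16\eta\quad\text{on }[-r,r]^2 .
\]
For $p,q\in[-r,r]^V$, put
\[
A(p,q)=L(p,q)-L(p,-r\one)-L(-r\one,q)+L(-r\one,-r\one).
\]
By \eqref{mixed}, $0\le A(p,q)\le A(r\one,r\one)\le64r^2\eta$. Since $L(0,0)=0$,
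\[
|L(p,q)-L(p,0)-L(0,q)|=|A(p,q)-A(p,0)-A(0,q)+A(0,0)|\le128r^2\eta .
\]
Thus $Z(p,q)-Z(p,0)Z(0,q)$ is $O(\eta)$ on a fixed cube. As its degree is bounded, its coefficients are $O(\eta)$ as well. Up to powers of $i$, these are the Fourier--Walsh coefficients of $F-F^{(1)}\otimes F^{(2)}$.
\end{proof}

The third lemma is a version of the exponential clustering theorem of \cite{HK06,NS06}.

\begin{lem}[Estimate on the lateral boundary]\label{L:lat}
If $\Delta>0$, $\operatorname{dist}(x,u)=R$ and $0<\tau\le T$, then $|f_{xu}(\tau)|\le2e^{-T\Delta}$.
\end{lem}

\begin{proof}
Let $f=f_{xu}$, $t_0=R/(2v)\ge4T$ and $w(z)=\exp(\Delta z^2/(4t_0))$. Integrating around the half-disc $\{|z|<t_0,\ \Re z>0\}$, we have
\[
f(\tau)w(\tau)=\frac1{2\pi i}\oint f(z)w(z)\frac{2z}{z^2-\tau^2}\,dz .
\]
For $z=t_0e^{i\theta}$ on the arc, \eqref{fdecay} gives
\[
|f(z)w(z)|\le\exp\big(\Delta t_0(\tfrac14\cos2\theta-\cos\theta)\big)\le e^{-\Delta t_0/4}\le e^{-T\Delta}.
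\]
So the arc contributes at most $\frac{16}{15}e^{-T\Delta}$. On the diameter, $|w|\le1$, and only $f(it)-f(-it)$ contributes, because the rest of the integrand is odd. Since $H$ is real, this difference is the expectation of the commutator in \eqref{LR}. The diameter thus contributes at most
\[
\frac2\pi e^{-R}\int_0^{t_0}\frac{e^{vt}-1}t\,dt\le\frac2\pi e^{-R/2}\le\frac2\pi e^{-T\Delta},
\]
by \eqref{gapbound} and \eqref{T}. As $w(\tau)\ge1$, the claim follows.
\end{proof}

We can now prove \eqref{main}. If $\Delta>0$, the upper bound follows from Lemma \ref{L:pass}, ii), together with \eqref{fdecay} and Lemma \ref{L:lat}. If $\Delta=0$, it follows from $g_x\le1$.

For the lower bound, let $t=(k+2)T$, and regard $F_t$ as a positive definite matrix. Its two largest eigenvalues have ratio $e^{-t\Delta}$. Testing on the constant vector shows that the largest is at least $2^{-|V|}$. The second is at most the distance in operator norm from $F_t$ to any matrix of rank one. By \eqref{SF}, Lemma \ref{L:fact} and Lemma \ref{L:pass}, i),
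\[
e^{-(k+2)T\Delta}\le C'_V\big(c_1R^{3d+3}\phi_R\big)^k ,
\]
with $C'_V$ independent of $k$. Taking $k$-th roots and letting $k\to\infty$ gives $e^{-T\Delta}\le c_1R^{3d+3}\phi_R$. Theorem \ref{T:main} is thereby reduced to Lemma \ref{L:pass}.
\end{proof}

\begin{corollary}[Finite-size criterion and continuity]\label{C:main}
Let $H$ and $H'$ satisfy \eqref{C1} and \eqref{C2}.

\noindent i) If every ball of radius $R+1$ of $H'$, with its centre, couplings and fields, is isomorphic to a ball of $H$, then
\[
\Delta(H')\ge\Delta(H)-c\,R^{-1}\log R .
\]
ii) Let $\Delta_L$ be the gap of a periodic model of this class on the torus $(\mathbb Z/L\mathbb Z)^d$, where $L\ge 2$ is a multiple of the period. Then $\Delta_\infty=\lim_L\Delta_L$ exists, and, with $c_2$ depending on the model,
\begin{equation}\label{torus}
|\Delta_{L'}-\Delta_L|\le c_2\,\frac{\log L}L\qquad\text{for all }L\le L'\le\infty .
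\end{equation}
iii) If $H$ and $H'$ are defined on the same graph, and their coefficients differ by at most $\delta\in(0,\frac12]$, then
\[
|\Delta(H)-\Delta(H')|\le c\,\delta^{1/(d+1)}\log(1/\delta).
\]
\end{corollary}

\begin{proof}
In i), we have $\phi_R(H')\le\phi_R(H)$, so \eqref{main2} applies. For large $L$, the tori of sides $L$ and $L'\ge L$ have the same balls up to a radius proportional to $L$. Applying i) in both directions gives ii); small $L$ are covered by \eqref{gapbound}.

For iii), let $H^x$ consist of the terms of $H'$ that touch $B_R(x)$ and the terms of $H$ that do not. It satisfies \eqref{C2}, and $\|H^x-H\|\le c\delta R^d$, so that $\Delta(H^x)\ge\Delta(H)-c\delta R^d$. The number $\phi_R(x)$ is the same for $H'$ and $H^x$. Apply the upper bound in \eqref{main} to each $H^x$, and the lower bound to $H'$. This gives
\[
\Delta(H')\ge\Delta(H)-c\delta R^d-cR^{-1}\log R .
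\]
Take $R=\lceil2\delta^{-1/(d+1)}\rceil$, and then exchange $H$ and $H'$.
\end{proof}

\noindent\textit{Remarks.} (i) By the remarks in Section 1, \eqref{torus} holds on even tori for the Heisenberg antiferromagnet, and for every XYZ model, of every spin and in every dimension. If $\Delta_L>c_2L^{-1}\log L$ for a \emph{single} $L$, then all larger tori have a unique ground state and a uniform gap. Conversely, every uniformly gapped model passes this test for large $L$. The spin-$\frac12$ XX chain has $\Delta_L\asymp1/L$ and $\Delta_\infty=0$, so only the logarithm in \eqref{torus} could be improved.

(ii) The matrices in \eqref{phi} have size at most $2^{DR^d}$. By \eqref{main2}, the gap can therefore be approximated within $\varepsilon$ in $|V|\exp(\operatorname{poly}(1/\varepsilon))$ operations, for arbitrary inhomogeneous couplings. In particular, $\Delta_\infty$ is computable from the couplings.

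(iii) By part iii), the gap cannot jump. A gapped antiferromagnet stays gapped under small changes of all its couplings, random or not. At the boundary of a gapped phase, the gap tends to zero.

\section{Cluster Representation}\label{S:cl}

It remains to prove Lemma \ref{L:pass}. We use the loop representation of T\'oth, Aizenman--Nachtergaele and Ueltschi \cite{To93,AN94,Ue13}, combined with the random-cluster representation of the transverse-field Ising model \cite{CKP91}.

\medskip
\noindent\textit{Proof of Lemma \ref{L:pass}.} Let $\mathbb T$ be the interval $[0,t]$ or the circle of length $t$. Place gates at times in $\mathbb T$ according to a Poisson process $\omega$, with the rates given by the coefficients in \eqref{rates}. Denote its intensity measure by $\nu$. The gates cut the lines $\{x\}\times\mathbb T$ into segments, and the constraints \eqref{gates} join these segments into \emph{clusters}. Let $\PP$ be the law of $\omega$, reweighted by $2^{\#\text{clusters}}$ and normalized. Give the clusters independent uniform signs, and write $s_X$ for the sign at $X\in V\times\mathbb T$. Then
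\[
\EE[s_Xs_Y]=\PP(X\lr Y),
\]
where $X\lr Y$ means that $X$ and $Y$ lie in the same cluster.

The Poisson average of the time-ordered product of the gates supported in a set $B$, during a time $\tau$, is a constant multiple of $e^{-\tau H_B}$. So, on the interval, the signs at times $0$ and $t$ have law $F_t$. On the circle, $\PP(X\lr Y)$ is the imaginary-time two-point function of $\sigma^1$ at inverse temperature $t$. Likewise, $g_x$ is a connection probability for $H_B$ on an interval of length $2T$.

Adding a gate changes the number of clusters by at most three. Mecke's formula for Poisson processes therefore gives, for $\Theta\ge0$,
\begin{equation}\label{mecke}
\frac18\int\EE\,\Theta(a,\omega)\,d\nu(a)\le\EE\sum_{a\in\omega}\Theta(a,\omega\setminus a)\le8\int\EE\,\Theta(a,\omega)\,d\nu(a).
\end{equation}

Fix $X=(x,\tau)$ such that $I=[\tau-T,\tau+T]\subset\mathbb T$, and let $B=B_R(x)$. Call a gate \emph{inner} if its sites lie in $B$ and its time lies in $I$. Let $\mathcal O$ be the $\sigma$-field generated by all other gates. Let $\xi$ be the set of gates with time in $I$ on edges from $B$ to its complement. For such a gate $a$, denote its endpoint in $B$ by $u_a$ and its time by $\tau_a$, and put $g(a)=g_x(u_a,|\tau_a-\tau|)$. If $\nu_\partial$ is the restriction of $\nu$ to gates of this kind, then
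\begin{equation}\label{mass}
\int d\nu_\partial\le cR^{d+1},\qquad\phi_R(x)=\sum_{y\in B}g_x(y,T)+\frac14\int g\,d\nu_\partial .
\end{equation}
Cut the lines $\{y\}\times I$, $y\in B$, at the points $(u_a,\tau_a)$, $a\in\xi$. Let $W$ be the set of ends of the resulting pieces, and define
\[
n=|W|=2|B|+2|\xi|,\qquad\Psi=2\sum_{y\in B}g_x(y,T)+2\sum_{a\in\xi}g(a).
\]
A cluster can leave $B\times I$ only through $W$. The following estimate holds whatever the configuration outside the box.

\begin{lem}[Comparison of boundary conditions]\label{L:bc}
Almost surely,
\[
\frac{\Psi}{5n^3}\le\PP(X\lr W\mid\mathcal O)\le5n^2\,\Psi .
\]
\end{lem}

Its proof rests on an elementary property of functions with positive real part.

\begin{lem}[Weak and strong fields]\label{L:herg}
Let $f$ be holomorphic, with $\Re f\ge0$, on $\{\Re z>0\}$. Suppose that $f$ extends to an odd holomorphic function on $\{|z|<1/\ell\}$, with real Taylor coefficients. Then, for all $K>0$,
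\[
0\le f(K)\le Kf'(0)\le(1+K^2\ell^2)\,f(K).
\]
\end{lem}

\begin{proof}
Since $f$ is real on the positive axis, its Herglotz representation reads
\[
f(z)=\alpha z+\int\frac z{z^2+\theta^2}\,d\rho(\theta),\qquad\alpha\ge0,\quad\rho\ge0 .
\]
As $\Re f(i\theta)=0$ for $|\theta|<1/\ell$, the measure $\rho$ is carried by $\{|\theta|\ge1/\ell\}$. On this set, $1\le(K^2+\theta^2)/\theta^2\le1+K^2\ell^2$.
\end{proof}

\noindent\textit{Proof of Lemma \ref{L:bc}.} Fix $\xi$. For given values of $s_X$ and $s_W=(s_w)_{w\in W}$, count the assignments of signs to the cut box that are compatible with the inner gates, and take the Poisson average over these gates. Call the result $F_\xi(s_X,s_W)$. Up to a constant, it is obtained by multiplying kernels of the operators $e^{-\tau'H_B}$, $\tau'\ge0$, and equality constraints, and summing over intermediate variables. By \eqref{SF}, $F_\xi\in\LY$.

For a partition $\pi$ of $W$, let $\langle\cdot\rangle^\pi$ be the probability measure proportional to $F_\xi$ times the indicator that $s_W$ is constant on each block of $\pi$. This product also belongs to $\LY$. Consider
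\[
f(z)=\frac{\big\langle s_X\prod_{w\in W}(1+zs_w)\big\rangle^\pi}{\big\langle\prod_{w\in W}(1+zs_w)\big\rangle^\pi}.
\]
For $\Re z>0$, the denominator does not vanish, and \eqref{LYdef} says that $1+z'f(z)\ne0$ whenever $\Re z'>0$. Hence $\Re f(z)\ge0$. For $|z|<1/(2n)$, the denominator differs from $1$ by at most $e^{1/2}-1<1$. By flip symmetry, $f$ is odd. Moreover,
\[
f'(0)=\Sigma^\pi:=\sum_{w\in W}\langle s_Xs_w\rangle^\pi,\qquad f(1)=m^+:=\langle s_X\mid s_W\equiv+1\rangle^\pi .
\]
The point is that $m^+$ \emph{does not depend on} $\pi$. Lemma \ref{L:herg}, with $K=1$ and $\ell=2n$, gives $m^+\le\Sigma^\pi\le5n^2m^+$. Therefore
\begin{equation}\label{compare}
\Sigma^\pi\le5n^2\,\Sigma^{\pi'}\quad\text{for any two partitions }\pi,\pi' .
\end{equation}
If $\pi_0$ merely rejoins the two ends at each cut, then $\langle\cdot\rangle^{\pi_0}$ describes the box with free boundary conditions. By time-reflection symmetry, $\Sigma^{\pi_0}=\Psi$. On the other hand, the conditional law of $(s_X,s_W)$ given $\mathcal O$ is $\langle\cdot\rangle^\pi$, where $\pi$ records the connections made by the non-inner gates and the segments outside the box. For this $\pi$,
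\[
\Sigma^\pi=\sum_{w\in W}\PP(X\lr w\mid\mathcal O),
\]
which lies between $\PP(X\lr W\mid\mathcal O)$ and $n$ times this probability. Now apply \eqref{compare} in both directions.\hfill$\square$

\medskip
We first prove part ii) of Lemma \ref{L:pass}. Let $\mathbb T$ be a circle of length $t>2T$. By \eqref{mecke} and \eqref{mass}, $\EE n\le cR^{d+1}$. Jensen's inequality then bounds $\EE(n+2)^{-3}$ from below by a constant times $R^{-3d-3}$. Using the lower bound in \eqref{mecke} for the sum over $\xi$, and then Lemma \ref{L:bc}, we get
\[
\phi_R(x)\le cR^{3d+3}\,\EE[\Psi/n^3]\le cR^{3d+3}\,\PP(X\lr W).
\]
If $X\lr W$, follow a connecting path until it first reaches $W$. Either it arrives at a point $(y,\tau\pm T)$, or there is a gate $a\in\xi$ such that $X\lr(u_a,\tau_a)$ in $\omega\setminus a$. By \eqref{mecke},
\[
\PP(X\lr W)\le\sum_{y\in B}\sum_\pm\PP\big(X\lr(y,\tau\pm T)\big)+8\int\PP\big(X\lr(u_a,\tau_a)\big)\,d\nu_\partial(a).
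\]
Since $\Delta>0$, the probability $\PP(X\lr(y,\tau'))$ tends to $f_{xy}(|\tau'-\tau|)$ as $t\to\infty$. Also, $\operatorname{dist}(x,u_a)=R$. Part ii) follows from \eqref{mass}.

We turn to part i). Let $\mathbb T=[0,t]$, with $t=(k+2)T$, and put $t_1=t-T$ and $Y=(y,0)$. Write $Y\lr_1X$ if the two points are joined by a path in their cluster which stays at times at most $t_1$. Define
\[
P(\tau)=\sup\big\{\PP\big(Y\lr_1(x,\tau')\big):x\in V,\ \tau\le\tau'\le t_1\big\}.
\]
Let $X=(x,\tau)$, with $T<\tau\le t_1$. Then $I\subset\mathbb T$, and $Y$ lies outside the enlarged box $Q=B_{R+1}(x)\times I$. Let $\mathcal E$ be the event that $Y\lr_1X'$ for some $X'\in Q$. Clearly,
\[
\{Y\lr_1X\}\subset\{X\lr W\}\cap\mathcal E .
\]
A path from $Y$, stopped on first reaching $Q$, uses no inner gate and no gate of $\xi$. So $\mathcal E$ is unaffected by adding or removing such gates. By Lemma \ref{L:bc},
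\begin{equation}\label{step}
\PP(Y\lr_1X)\le5\,\EE[n^2\Psi\,1_{\mathcal E}]\le cR^{2d+2}\phi_R(x)\,\PP(\mathcal E).
\end{equation}
For the second inequality, expand $n^2\Psi$ into sums over at most three distinct gates of $\xi$, apply the upper bound in \eqref{mecke} to each gate, and use \eqref{mass}.

On $\mathcal E$, the stopped path enters $Q$ in one of two ways, in either case at a time in $[\tau-T,t_1]$. It may arrive at one of the $2|B_{R+1}(x)|$ points with time $\tau\pm T$. Otherwise, it arrives through a gate $a$ on an edge leaving $B_{R+1}(x)$. In that case, if $X'$ is the outer endpoint of $a$, then $Y\lr_1X'$ in $\omega\setminus a$. Such gates have total intensity at most $cR^{d+1}$, so \eqref{mecke} gives
\[
\PP(\mathcal E)\le cR^{d+1}P(\tau-T).
\]
Combining this with \eqref{step}, and using that $P$ is non-increasing, we find
\[
P(\tau)\le c_1R^{3d+3}\phi_R\;P(\tau-T)\qquad\text{for }T<\tau\le t_1 .
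\]
Since $t_1=(k+1)T$ and $P(T)\le1$, it follows that $P(t_1)\le(c_1R^{3d+3}\phi_R)^k$. Finally, if $Y\lr(y',t)$, then $Y\lr_1(x,t_1)$ for some $x\in V$. This proves part i), and completes the proof of Theorem \ref{T:main}.\hfill$\square$

\section{Epilogue}\label{S:epi}

We end by returning to the classical ferromagnets of \cite{FR17}, now at $h=0$. Let $N\ge2$. On a finite set $V$, consider spins $\varphi_x$ with the uniform a-priori measure on the unit sphere of $\mathbb R^N$, and with Gibbs weight
\begin{equation}\label{cl}
\exp\Big(\sum_{\{x,y\}}\sum_{i=1}^NJ^i_{xy}\varphi^i_x\varphi^i_y+\sum_xh_x\cdot\varphi_x\Big),\qquad J^1_{xy}\ge\max_{i\ge2}|J^i_{xy}| .
\end{equation}
Write $h_x=(h^1_x,h_x^\perp)$. Sun \cite[Corollary 1]{Su26} has proved that the partition function does not vanish if
\begin{equation}\label{tube}
\Re h^1_x>|\Im h^\perp_x|\quad\text{for all }x .
\end{equation}
His theorem allows additional terms $A_x(\varphi^1_x)^2$, $A_x\ge0$, in the exponent. The isotropic case is also due to Liu \cite{Liu26}.

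For $B\subset V$, let $G_B(x,y)=\langle\varphi^1_x\varphi^1_y\rangle$ be the two-point function of the system restricted to $B$, at $h=0$. Let $\partial B$ be the set of sites of $B$ coupled to $V\setminus B$, and fix $K>0$ with $K\ge2\max_u\sum_wJ^1_{uw}$.

\begin{thmbis}[Simon--Lieb inequality for every $N$]
Let $x\in B$ and $y\in V\setminus B$. Set $\Gamma_B=\sum_{u\in\partial B}G_B(x,u)$ and $C_B=3(1+K^2|\partial B|^2)$. Then
\begin{gather}
G_V(x,y)\le C_B\,\Gamma_B\sum_{u\in B,\,w\notin B}J^1_{uw}\,G_V(w,y),\label{SL}\\
C_B^{-1}\,\Gamma_B\le\sum_{u\in\partial B}G_V(x,u)\le C_B\,\Gamma_B .\label{SL2}
\end{gather}
\end{thmbis}

\begin{proof}
We first show that $m_x(h)=\langle\varphi^1_x\rangle_h$ has non-negative real part on \eqref{tube}. Add a new spin $\varphi_*$, with field $ze_1$ and coupling $\delta\varphi^1_x\varphi^1_*$, $\delta>0$. This multiplies the partition function by
\[
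\hat\mu(z)+\delta\,m_x(h)\,\hat\mu'(z)+O(\delta^2),
\]
where $\hat\mu$ is the Laplace transform of one component of a free spin. Up to an elementary factor, $\hat\mu$ is a Bessel function, and it has a simple zero $z_0$ on the imaginary axis. For small $\delta$, this zero moves to $z_0-\delta m_x(h)+O(\delta^2)$. It cannot enter the right half-plane, so $\Re m_x(h)\ge0$.

By Hurwitz's theorem, both the absence of zeros and the bound $\Re m_x\ge0$ extend to connected holomorphic families of fields that lie in the closure of \eqref{tube} and contain a real field. They also survive the limit $A_w\to\infty$, which turns $\varphi_w$ into an Ising spin $\pm e_1$.

Call a system an \emph{extension} of $B$ if it consists of the system on $B$, further vector or Ising spins coupled as in \eqref{cl}, and real transverse fields on $\partial B$, subject to the following condition: for all values of the further spins, the total field $\mathbf h$ acting on $B$ is supported on $\partial B$ and satisfies $|\mathbf h_u|\le K/2$. Both $B$ and $V$ are extensions of $B$. For an extension, let
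\[
\Gamma=\sum_{u\in\partial B}\langle\varphi^1_x\varphi^1_u\rangle ,
\]
and let $M$ be the magnetization at $x$ after a field $Ke_1$ has been added on $\partial B$.

Given weights $a_u\ge0$, Lemma \ref{L:herg} applies to the magnetization at $x$ in the additional field $(za_ue_1)_{u\in\partial B}$, with $\ell=\sum_ua_u$. Indeed, for $|z|<1/\ell$ the Gibbs weight has positive real part. Taking $a$ concentrated at one site shows that each term of $\Gamma$ is non-negative. Taking a general $a$, and then $a\equiv1$, gives
\begin{equation}\label{two}
m_x(ae_1)\le\Gamma\max_ua_u,\qquad M\le K\Gamma\le(1+K^2|\partial B|^2)\,M .
\end{equation}
Let $m^B_x$ and $M_B$ refer to $B$ alone. For $\mathbf h$ as above, the function
\[
\zeta\mapsto m^B_x(Ke_11_{\partial B}+\zeta\mathbf h)
\]
is holomorphic, with non-negative real part, for $|\zeta|<2$. By Harnack's inequality, its value at $\zeta=1$ lies between $M_B/3$ and $3M_B$. Conditioning on the further spins shows that $M$ is an average of such values. Together with \eqref{two}, this gives
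\begin{equation}\label{ext}
C_B^{-1}\Gamma_B\le\Gamma\le C_B\Gamma_B\quad\text{for every extension of }B .
\end{equation}
In particular, \eqref{SL2} holds.

For \eqref{SL}, we use the Edwards--Sokal--Wolff construction \cite{ES88,Wo89} outside $B$. Given the spins, open each pair $\{w,w'\}\subset V\setminus B$ independently, with probability $1-\exp(-2J^1_{ww'}(\varphi^1_w\varphi^1_{w'})_+)$. Let $\mathcal O$ be generated by the open pairs and by $\rho_w=|\varphi^1_w|$ and $\varphi^\perp_w$, $w\notin B$. Given $\mathcal O$, each open cluster carries one Ising spin, the common sign of its first components. This spin is coupled ferromagnetically to the first components on $\partial B$.

Let $\mathcal C$ be the cluster of $y$. The system on $B$, with the transverse fields coming from outside and the signs of the clusters other than $\mathcal C$, is an extension of $B$. If the sign of $\mathcal C$ is $+1$, it acts on this extension as the field $ae_1$, where $a_u=\sum_{w\in\mathcal C}J^1_{uw}\rho_w$. By flip symmetry, \eqref{two} and \eqref{ext},
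\[
\EE[\varphi^1_x\varphi^1_y\mid\mathcal O]=\rho_y\,m_x(ae_1)\le C_B\Gamma_B\sum_{u\in B,\,w\notin B}J^1_{uw}\,\rho_w\rho_y1_{\{w\in\mathcal C\}} .
\]
Given the moduli and transverse components in $B$ as well, all the signs form an Ising ferromagnet. Hence the signs of distinct clusters are non-negatively correlated, and $\EE[\rho_w\rho_y1_{\{w\in\mathcal C\}}]\le G_V(w,y)$. Taking expectations proves \eqref{SL}.
\end{proof}

This yields the classical counterpart of \eqref{main2}. Consider the isotropic nearest-neighbour model on $\mathbb Z^d$ at inverse temperature $\beta>0$. Let $G$ be a limit of its two-point functions on even tori, and let
\[
m=-\limsup_{|x|\to\infty}|x|_\infty^{-1}\log G(0,x)
\]
be the mass gap at $h=0$. Let $\Gamma_R$ denote $\Gamma_B$ for $B=[-R,R]^d$ and $x=0$. Iterating \eqref{SL} gives $e^{-m(R+1)}\le cR^{3d-3}\Gamma_R$. The spectral representation provided by reflection positivity gives $G(0,x)\le e^{-m|x|_\infty}$, so that $\Gamma_R\le cR^{3d-3}e^{-mR}$, by \eqref{SL2}. Hence, with constants depending on $d$, $N$ and $\beta$,
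\[
m=\frac1R\log\frac1{\Gamma_R}+O\Big(\frac{\log R}R\Big).
\]
In particular, for every $N$, positivity of the mass gap at $h=0$ can always be established by a computation in one finite box. This extends the finite algorithm of \cite{Si80,Li80,Ri80} from one and two components to all $N$.

Our results do not determine which models are gapped. They reduce the proof of a gap, whenever there is one, to a finite computation, and we have not tried to make the constants small enough for practical use. Condition \eqref{C2} excludes frustrated antiferromagnets and antiferromagnets in a uniform field. The latter still obey the Lee--Yang theorem, but the representation of Section \ref{S:cl} does not apply to them. Finally, we do not know whether the polynomial factor in \eqref{SL} can be removed for $N\ge3$.

\end{document}
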